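\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\title{The Motivic Manin Conjecture for Rational Curves on Varieties with a Dense Solvable Orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calF}{\mathcal{F}}
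\newcommand{\calM}{\mathcal{M}}
\newcommand{\Mhat}{\widehat{\mathcal{M}}}
\newcommand{\Var}{\mathsf{Var}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\coef}{\operatorname{coef}}
\newcommand{\Hdg}{\operatorname{Hdg}}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex variety on which a connected solvable group has a dense orbit with connected stabilizer. We give an exact formula for the class, in the Grothendieck ring of varieties, of the space of maps $\PP^1\to X$ of any given degree which meet this orbit. We deduce that the normalized class converges in the dimension filtration to the motivic Tamagawa number of $X$ if the group has finitely many orbits, as in the spherical case, or if $\dim X\le 3$. This answers a question of Peyre for rational curves on these varieties. For arbitrary $X$ the Hodge realizations converge, but we exhibit a Fano fourfold for which the classes themselves do not.
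\end{abstract}

\maketitle

\markboth{Motivic Manin conjecture and solvable orbits}{Motivic Manin conjecture and solvable orbits}

\section{Introduction}\label{sec:intro}

All varieties in this paper are over $\CC$. Let $K_0(\Var)$ be their Grothendieck ring, let $\LL=[\AA^1]$, and let $\calM=K_0(\Var)[\LL^{-1}]$. For $i\in\ZZ$, let $\calF_i\subseteq\calM$ be spanned by the elements $[V]\LL^{-j}$ with $\dim V-j\le i$. The completion of $\calM$ for this \emph{dimension filtration} is denoted $\Mhat$, and we keep the name $\calF_i$ for the closure of $\calF_i$ in $\Mhat$.

Let $X$ be a smooth irreducible projective variety of dimension $n\ge1$, with an action of a connected solvable linear algebraic group $B$. We assume throughout that
\begin{equation}\label{eq:star}
  \text{$B$ has a dense orbit $Y\subseteq X$, and the stabilizer of a point of $Y$ is connected.}\tag{$*$}
\end{equation}
The boundary $D=X\setminus Y$ is a union of prime divisors $D_1,\dots,D_s$, which may be singular and need not meet transversally. They generate $\Pic X$ and span the effective cone. For a curve class $\delta\in\Hom(\Pic X,\ZZ)$, put $d_\alpha=\delta\cdot D_\alpha$ and $d=(d_1,\dots,d_s)$, and consider the quasi-projective variety
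\[
  H_\delta=\bigl\{f\colon\PP^1\to X\ :\ f_*[\PP^1]=\delta,\quad f(\PP^1)\cap Y\neq\emptyset\bigr\}.
\]
Its expected dimension is $n-\delta\cdot K_X$. We write $\delta\to\infty$ if $\min_\alpha d_\alpha\to\infty$, that is, if $\delta$ moves arbitrarily far from the boundary of the dual of the effective cone.

Let $\rho$ be the rank of $\Pic X$. The \emph{motivic Tamagawa number} of $X$ is
\[
  \tau(X)=\frac{\LL^n}{(1-\LL^{-1})^{\rho}}\prod_{p\in\PP^1}\Bigl((1-\LL^{-1})^{\rho}\,[X]\,\LL^{-n}\Bigr),
\]
where the product is a motivic Euler product (see Section~\ref{subsec:euler}). The motivic form of Manin's conjecture is the following question. It was asked by Peyre~\cite[Question~5.4]{Peyre} for general varieties close to being Fano, and the form of the limit is taken from Faisant~\cite{Faisant-toric}.

\begin{question}
Does $[H_\delta]\,\LL^{\delta\cdot K_X}$ converge in $\Mhat$ to $\tau(X)$ as $\delta\to\infty$?
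\end{question}

There is also a weaker version. Let $\Hdg$ be the ring homomorphism $[V]\mapsto\sum_k(-1)^k[H^k_c(V)]$ to the Grothendieck ring of mixed Hodge structures, completed as the weight tends to $-\infty$. Since $\Hdg(\calF_i)$ has weights at most $2i$, it extends continuously to $\Mhat$. We speak of \emph{convergence in weight} when we mean convergence after applying $\Hdg$. Our main result addresses both versions.

\begin{theorem}\label{thm:main}
Suppose $X$ satisfies \eqref{eq:star}.
\begin{enumerate}[label=(\alph*)]
\item If every $D_\alpha$ is stably birational to a curve (for example, if it is rational), then the product defining $\tau(X)$ converges in $\Mhat$, and
\[
  \lim_{\delta\to\infty}[H_\delta]\,\LL^{\delta\cdot K_X}=\tau(X)\qquad\text{in }\Mhat.
\]
\item With no hypothesis on the $D_\alpha$, both assertions of (a) hold in weight.
\item If a smooth projective model of some $D_\alpha$ has a nonzero holomorphic form of positive even degree, then $[H_\delta]\,\LL^{\delta\cdot K_X}$ diverges in $\Mhat$ along every sequence $\delta\to\infty$.
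\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose $X$ satisfies \eqref{eq:star}. If $B$ has finitely many orbits on $X$, or if $\dim X\le3$, then the Question has a positive answer.
\end{corollary}

A Borel subgroup has finitely many orbits on a spherical variety~\cite{Brion,Vinberg}. Thus Corollary~\ref{cor:main} covers every smooth projective spherical variety whose generic Borel stabilizer is connected. Among these are all smooth projective two-sided equivariant compactifications of connected reductive groups, such as the wonderful compactifications. It also covers smooth Schubert varieties, and Theorem~\ref{thm:main}(a) applies to the Bott--Samelson resolutions of the singular ones. If $B$ is unipotent then all stabilizers are connected, so Theorem~\ref{thm:main}(b) applies to every smooth projective variety with a dense unipotent orbit. The bound $\dim X\le3$ is sharp: the answer to the Question is negative for the Fano fourfold of Example~\ref{ex:fourfold}.

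All of this follows from a formula which is valid in every degree. For $m\in\NN^s$, let $\mu_m\in\calM$ be the motivic volume of the set of arcs on $X$ having order of contact $m_\alpha$ with $D_\alpha$ for each $\alpha$. Explicitly, $\mu_m=[A_{m,j}]\LL^{-n(j+1)}$ for any $j\ge|m|=\sum_\alpha m_\alpha$, where $A_{m,j}$ is the variety of $j$-jets with these orders of contact. In variables $w=(w_1,\dots,w_s)$, put
\[
  F(w)=\mu_0^{-1}\sum_{m\in\NN^s}\mu_m\,w^m .
\]

\begin{theorem}\label{thm:exact}
Suppose $X$ satisfies \eqref{eq:star}. For every $\delta$ we have
\[
  [H_\delta]\,\LL^{\delta\cdot K_X}=[Y]\cdot\coef_{w^d}\Bigl(F(w)^{[\PP^1]}\Bigr)\qquad\text{in }\Mhat,
\]
where the exponent refers to the power structure recalled in Section~\ref{subsec:euler}.
\end{theorem}

The proof runs as follows. The orbit $Y$ is a tower of $\GG_a$-torsors over a torus, and we lift a rational curve through this tower one step at a time. Each step is a Mittag-Leffler problem on $\PP^1$. The data of the problem depend on the earlier choices, but the space of solutions is always an affine line. This identifies $H_\delta$, up to cutting and pasting, with a space of labelled configurations on $\PP^1$ (Proposition~\ref{prop:global}). A Jacobian computation, carried out in Section~\ref{subsec:volumes}, expresses the classes of the spaces of labels through the $\mu_m$. Finally we factor $F(w)^{[\PP^1]}$ into the Kapranov zeta functions of the $D_\alpha$ and a convergent series.

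We do not treat source curves of positive genus, or the refinement in~\cite{Faisant-toric} where jets are prescribed at finitely many points. In both cases the Mittag-Leffler problems become obstructed. Nor do we treat disconnected stabilizers, which occur for instance for complete quadrics.

\subsection{Related work}

For toric varieties, the Question was answered through work of Bourqui~\cite{Bourqui}, Bilu--Das--Howe~\cite{BDH} and Faisant~\cite{Faisant-toric}, who also handles twisted products with toric fibers; see also~\cite{Bilu-Faisant}. For equivariant compactifications of vector groups, Faisant~\cite{Faisant-additive} proved convergence in weight, in every genus, building on Chambert-Loir--Loeser~\cite{CLL} and Bilu~\cite{Bilu}. Further cases are hypersurfaces of low degree~\cite{Bilu-Browning,Burel} and the split quintic del Pezzo surface~\cite{BFG}, while flag varieties are accessible through Kapranov's motivic Eisenstein series~\cite{Kapranov}. To our knowledge, the Question was open for wonderful compactifications and for compactifications of non-commutative unipotent groups. Manin's conjecture over number fields for compactifications of solvable groups is treated in~\cite{Manin-solvable}.

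The closest earlier work is that of Boyer--Hurtubise--Milgram~\cite{BHM}. Following Gravesen~\cite{Gravesen}, they describe based maps as configurations of principal parts when $B$ acts freely on $Y$, and they prove homological stability in that case. Proposition~\ref{prop:global} is an algebraic version of their description which allows stabilizers. Homological stability does not imply convergence in $\Mhat$, as Example~\ref{ex:fourfold} shows. Bryan--Elek--Manners--Salafatinos--Vakil~\cite{BEMSV} compute the class of the space of based maps to the complete flag variety by lifting through a tower of quotients of the target, where the class of the space of lifts does not depend on the map being lifted. We use the same device with a different tower.

The obstruction in Theorem~\ref{thm:main}(c) is the growth of holomorphic forms on symmetric powers. It was used by Larsen--Lunts~\cite{Larsen-Lunts}, and by Litt~\cite{Litt} in his study of the stabilization conjecture of Vakil--Wood~\cite{Vakil-Wood}. Faisant~\cite{Faisant-toric} already cautions that convergence in $\Mhat$ may be too much to expect in general.

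\section{Proof of the main result}

\subsection{Normal forms and a tower of torsors}\label{subsec:tower}

We begin with the structure of the open orbit.

\begin{lemma}\label{lem:tower}
After replacing $B$ by a connected closed subgroup which is still transitive on $Y$, we can write $B=T\ltimes U$, with $T\cong\GG_m^r$ and $U$ unipotent, so that there is a tower of $B$-equivariant maps
\[
  Y=Y_b\to Y_{b-1}\to\dots\to Y_0=B/U=T
\]
with the following properties. For $1\le i\le b$ there are an isomorphism $Y_i\cong Y_{i-1}\times\AA^1$ over $Y_{i-1}$, with last coordinate $x_i$, a homomorphism $\varphi_i\colon\GG_a\to U$, and a character $\chi_i$ of $B$, such that
\begin{enumerate}[label=(\roman*)]
\item $\varphi_i(c)$ acts trivially on $Y_{i-1}$, and $x_i(\varphi_i(c)y)=x_i(y)+c$;
\item $x_i(gy)-\chi_i(g)x_i(y)$ is a regular function on $B\times Y_{i-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
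Write $B=T_0\ltimes U$ and $Y=B/S$. As $S$ is connected, we can choose the base point so that $S=T_S\ltimes(S\cap U)$ for a subtorus $T_S\subseteq T_0$. Choose a subtorus $T$ with $T_0=T\times T_S$. Then $T\ltimes U$ is transitive on $Y$, with stabilizer $S\cap U$. So we may assume $B=T\ltimes U$ and $S\subseteq U$.

By Lie's theorem there is a chain $U=U_0\supset U_1\supset\dots\supset\{1\}$ of connected normal subgroups of $B$ with $U_j/U_{j+1}\cong\GG_a$. Let the $Y_i$ be the varieties $B/SU_j$, with repetitions removed. Consider a step $Y_i=B/SU_{j+1}\to Y_{i-1}=B/SU_j$. The group $G=U_j/U_{j+1}$ acts trivially on $Y_{i-1}$ and transitively on the fibers. Its stabilizers are proper closed subgroups of $\GG_a$, hence trivial. Thus $Y_i\to Y_{i-1}$ is a $\GG_a$-torsor. By induction $Y_{i-1}$ is affine, so the torsor is trivial. This gives $x_i$, and (i) holds for any one-parameter subgroup $\varphi_i$ of $U_j$ lifting $G$.

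Finally, $B$ acts on $G$ by conjugation through a character $\chi_i$. The expression in (ii) is unchanged when $y$ is translated by $G$, so it descends to $B\times Y_{i-1}$.
\end{proof}

We thus have coordinates $(t,x)=(t_1,\dots,t_r,x_1,\dots,x_b)$ identifying $Y$ with $\GG_m^r\times\AA^b$. Since $Y$ is affine, $D$ has pure codimension one. Since $\Pic Y=0$ and the units of $Y$ are the monomials in $t$ up to scalars, $\Pic X$ is the quotient of $\bigoplus_\alpha\ZZ D_\alpha$ by the divisors of the $t_j$. In particular
\begin{equation}\label{eq:rank}
  \rho=s-r,\qquad \mu_0=[Y]\LL^{-n}=(1-\LL^{-1})^r .
\end{equation}
By Borel's fixed point theorem, every nonempty complete linear system has a $B$-stable member, so the $D_\alpha$ span the effective cone. We define integers $\kappa_\alpha$ by
\[
  \omega=\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_r}{t_r}\wedge dx_1\wedge\dots\wedge dx_b,
  \qquad \operatorname{div}(\omega)=-\sum_\alpha\kappa_\alpha D_\alpha ,
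\]
so that $\delta\cdot K_X=-\kappa\cdot d$.

\begin{definition}\label{defn:normal}
Let $\OO=\CC[[z]]$ and $K=\CC((z))$.
\begin{itemize}
\item A point $y\in Y(K)$ extends to an arc on $X$. Its \emph{contact vector} $m(y)\in\NN^s$ records the orders of contact of this arc with the $D_\alpha$.
\item A point $\nu\in Y(K)$ is \emph{normal} if each $t_j(\nu)$ is a power of $z$ and each $x_i(\nu)$ lies in $z^{-1}\CC[z^{-1}]$.
\item $N_m$ is the set of normal points with contact vector $m$.
\item $Q=T\times\AA^b$, and $g\colon Q\to B$ is the map $g(a,c)=a\,\varphi_1(c_1)\cdots\varphi_b(c_b)$.
\end{itemize}
\end{definition}

As $B$ is connected it preserves each $D_\alpha$, so the contact vector is invariant under $B(\OO)$. We have $m(y)=0$ exactly when $y\in Y(\OO)$, so $N_0$ is a single point.

Contact vectors can be read off from the coordinates. If $\sum_\alpha a_\alpha D_\alpha$ is base point free and $h_0,\dots,h_k\in\CC[Y]$ is a basis of its sections, then
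\[
  \min_l\ord h_l(y)=-\sum_\alpha a_\alpha m_\alpha(y).
\]
Each $D_\alpha$ is a difference of two such divisors. Hence $m(y)$ is determined by the orders at $y$ of finitely many fixed regular functions on $Y$. Conversely, the pole order at $y$ of a given regular function is bounded in terms of $m(y)$, and
\begin{equation}\label{eq:ord-t}
  \ord t_j(y)=\sum_\alpha\ord_{D_\alpha}(t_j)\,m_\alpha(y).
\end{equation}
It follows that $N_m$ is a constructible subset of a finite-dimensional affine space.

\begin{lemma}\label{lem:normal-form}
Every $y\in Y(K)$ can be written uniquely as $y=g(a,c)\,\nu$ with $(a,c)\in Q(\OO)$ and $\nu$ normal. The elements $a,c_1,\dots,c_i$ and the image of $\nu$ in $Y_i(K)$ depend only on the image of $y$ in $Y_i(K)$.
\end{lemma}

\begin{proof}
For any $(a,c)\in Q(\OO)$, put $\nu=g(a,c)^{-1}y$ and $g_i=a\,\varphi_1(c_1)\cdots\varphi_i(c_i)$. Then $g_{i-1}^{-1}y=\varphi_i(c_i)\cdots\varphi_b(c_b)\nu$, so Lemma~\ref{lem:tower}(i) gives
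\begin{equation}\label{eq:recursion}
  t(y)=a\,t(\nu),\qquad x_i(g_{i-1}^{-1}y)=c_i+x_i(\nu).
\end{equation}
Thus $\nu$ is normal if and only if $a_j=t_j(y)z^{-\ord t_j(y)}$ for all $j$, and $c_i$ is the power series part of $x_i(g_{i-1}^{-1}y)$ for all $i$. These conditions determine $a,c_1,\dots,c_b$ in turn, and the $i$th step uses only the image of $y$ in $Y_i(K)$.
\end{proof}

We call $\nu$ the \emph{normal form} of $y$. For $d\in\NN^s$, let $C_d$ be the set of families $(\nu_p)_{p\in\PP^1}$ of normal points with $\sum_p m(\nu_p)=d$. This is a labelled configuration space. It is the disjoint union, over the tuples $(k_m)_{m\neq0}$ with $\sum k_m m=d$, of the constructible sets
\[
  \Bigl(\bigl((\PP^1)^{\sum k_m}\setminus\text{diagonals}\bigr)\times\prod_m N_m^{k_m}\Bigr)\Big/\prod_m\mathfrak S_{k_m}.
\]

We will use the fact that two constructible sets have the same class in $K_0(\Var)$ if there is a bijection between them with constructible graph. Indeed, in characteristic zero the two projections from the graph are isomorphisms on the pieces of suitable stratifications.

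\begin{proposition}\label{prop:global}
If $d\in\NN^s$ comes from a curve class $\delta$, then $[H_\delta]=[Y]\,[C_d]$ in $K_0(\Var)$.
\end{proposition}

\begin{proof}
For $p\in\PP^1$, identify the completed local ring at $p$ with $\OO$ by means of the parameter $z-p$, or $1/z$ if $p=\infty$. A map $f\in H_\delta$ is the same thing as a point $y\in Y(\CC(z))$ whose contact vectors at the points $p$ sum to $d$. At each $p$, write $y=g(q_p)\nu_p$ as in Lemma~\ref{lem:normal-form}. Define
\[
  \Phi\colon H_\delta\to Q\times C_d,\qquad y\mapsto\bigl(q_\infty(0),(\nu_p)_p\bigr).
\]

We claim that $\Phi$ is bijective. Fix $(a^\circ,c^\circ)\in Q$ and $(\nu_p)\in C_d$. We show by induction on $i$ that there is a unique $y_i\in Y_i(\CC(z))$ such that:
\begin{itemize}
\item at every $p$, its normal form is the image of $\nu_p$ in $Y_i(K)$;
\item at $\infty$, the series $a,c_1,\dots,c_i$ have constant terms $a^\circ,c_1^\circ,\dots,c_i^\circ$.
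\end{itemize}

For $i=0$ we need rational functions $t_j$ with prescribed divisor and prescribed leading coefficient at $\infty$. By \eqref{eq:ord-t}, the prescribed divisor has degree
\[
  \sum_\alpha\ord_{D_\alpha}(t_j)\,d_\alpha=\delta\cdot\operatorname{div}(t_j)=0 .
\]
So there is exactly one solution.

Given $y_{i-1}$, a lift has the form $y_i=(y_{i-1},x)$ with $x\in\CC(z)$. At each $p$, the element $g_{i-1}\in B(\OO)$ appearing in \eqref{eq:recursion} is already determined; call it $g_p$. By Lemma~\ref{lem:tower}(ii),
\[
  x_i(g_p^{-1}y_i)=\chi_i(g_p)^{-1}x+h_p ,
\]
where $h_p\in K$ does not depend on $x$, and $h_p\in\OO$ whenever $y_{i-1}$ is regular at $p$. By \eqref{eq:recursion}, our requirement is that
\[
  \chi_i(g_p)^{-1}x+h_p-x_i(\nu_p)
\]
lie in $\OO$ for every $p$, and have constant term $c_i^\circ$ for $p=\infty$. Now $\chi_i(g_p)$ is a unit of $\OO$. So these conditions prescribe the polar part of $x$ at each point, which is zero at all but finitely many points, together with the constant term of $x$ at $\infty$. By partial fractions there is exactly one such $x$.

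The resulting point $y_b$ has the same contact vectors as the $\nu_p$. The corresponding map has class $\delta$, because the $D_\alpha$ generate $\Pic X$. This proves the claim.

It remains to see that the graph of $\Phi$ is constructible. On $H_\delta$, the coordinates of $y$ are rational functions of bounded degree, and at most $|d|$ points $p$ have a nonzero contact vector. In the recursion \eqref{eq:recursion} at $p$, all the points $g_{i-1}^{-1}y$ have contact vector at most $d$, so their coordinates have poles of bounded order. Therefore $\nu_p$ and $q_\infty(0)$ are obtained from a bounded number of Laurent coefficients of $y$ by a bounded number of field operations and tests for vanishing. By Chevalley's theorem the graph is constructible. Since $[Q]=[Y]$, the proposition follows.
\end{proof}

The facts we need about the labels are collected in the next proposition, whose proof is postponed to Section~\ref{subsec:volumes}. We write $e_\alpha$ for the standard basis vectors of $\NN^s$.

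\begin{proposition}\label{prop:local}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item For every $m\in\NN^s$ we have $\mu_m=\mu_0\,[N_m]\,\LL^{-\kappa\cdot m}$.
\item In $\Mhat$ we have $\mu_m\to0$ as $|m|\to\infty$, and $\sum_m\mu_m=[X]\LL^{-n}$.
\item We have $\mu_{e_\alpha}\equiv[D_\alpha]\LL^{-n}$ modulo $\calF_{-2}$, and $\mu_m\in\calF_{-2}$ for $|m|\ge2$.
\end{enumerate}
\end{proposition}

\subsection{Motivic Euler products}\label{subsec:euler}

For $V$ quasi-projective, put $\sigma_j([V]\LL^{-l})=[\Sym^jV]\LL^{-jl}$. This extends uniquely to maps $\sigma_j\colon\calM\to\calM$ such that $a\mapsto\sum_j\sigma_j(a)w^j$ takes sums to products. (Compatibility with $\LL$ is Totaro's lemma~\cite[Lemma~4.4]{Gottsche}.) We have
\begin{equation}\label{eq:sigma-bound}
  \sigma_j(\calF_i)\subseteq\calF_{ij},
\end{equation}
because this holds on generators, and the series with constant term $1$ and $j$th coefficient in $\calF_{ij}$ form a group. Hence the $\sigma_j$ extend continuously to $\Mhat$. The map
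\[
  \Exp\Bigl(\sum_{m\neq0}a_mw^m\Bigr)=\prod_{m\neq0}\ \sum_{j\ge0}\sigma_j(a_m)\,w^{jm}
\]
is an isomorphism from the additive group of series with constant term $0$ to the multiplicative group of series with constant term $1$. We call its inverse $\Log$, and put $A^{c}=\Exp(c\Log A)$.

Gusein-Zade, Luengo and Melle-Hern\'andez~\cite{GLM1,GLM2} show that when $c=[V]$ and the coefficients of $A$ are classes of varieties, $A^c$ is the generating series of configurations of distinct points of $V$ labelled by these varieties. In our situation this says
\begin{equation}\label{eq:GLM}
  \sum_{d}[C_d]\,w^d=\Bigl(\sum_m[N_m]\,w^m\Bigr)^{[\PP^1]}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
If some $d_\alpha$ is negative, both sides vanish. Otherwise, substitute $\LL^{-\kappa_\alpha}w_\alpha$ for $w_\alpha$ in \eqref{eq:GLM}. This substitution commutes with $\Exp$. By Proposition~\ref{prop:local}(i), it turns $\sum_m[N_m]w^m$ into $F(w)$. Now apply Proposition~\ref{prop:global}.
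\end{proof}

\begin{example}
Let $B=\GG_a^n$ act on $X=\PP^n$. Then $N_m$ consists of the $n$-tuples of polar parts with maximal pole order exactly $m$, so $\sum_m[N_m]w^m=(1-w)/(1-\LL^nw)$. Hence
\[
  \sum_{d\ge0}[H_d]\,w^d=\LL^n\,\frac{(1-w)(1-\LL w)}{(1-\LL^nw)(1-\LL^{n+1}w)}.
\]
For $n=d=1$ this gives $\LL(\LL^2-1)=[\operatorname{PGL}_2]$.
\end{example}

We next explain how to set all the variables equal to $1$. Let $R\subseteq\Mhat[[w]]$ be the ring of series whose coefficients tend to $0$. Evaluation $A\mapsto A(1)$ is a ring homomorphism $R\to\Mhat$. Let $R_i\subseteq R$ consist of the series with constant term $0$ and all coefficients in $\calF_i$.

Let $i\le-1$. By \eqref{eq:sigma-bound}, $\Exp(a)\in1+a+R_{2i}$ for $a\in R_i$. By successive approximation, $\Exp$ is therefore a bijection $R_i\to1+R_i$. In the same way,
\[
  \exp(a):=\sum_{j\ge0}\sigma_j(a)
\]
defines a continuous group isomorphism $\calF_i\to1+\calF_i$, whose inverse we call $\log$. For $a=\sum a_mw^m\in R_{-1}$ we have
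\begin{equation}\label{eq:evaluate}
  \Exp(a)(1)=\prod_m\exp(a_m)=\exp(a(1)).
\end{equation}

\begin{definition}\label{defn:summable}
An element $a\in\calF_0$ is \emph{summable} if $\sigma_j(a)\to0$, so that the series $\exp(a)$ converges. For $u\in1+\calF_{-1}$ we put
\[
  \prod_{p\in\PP^1}u=\exp\bigl([\PP^1]\log u\bigr),
\]
and we say that the product converges if $[\PP^1]\log u$ is summable. Summability and convergence in weight are defined by applying $\Hdg$ to the terms $\sigma_j(a)$.
\end{definition}

Elements of $\calF_{-1}$ are summable. A sum of summable elements is summable, and $\exp$ takes such sums to products.

\begin{lemma}\label{lem:evaluation}
Let $\varepsilon_1,\dots,\varepsilon_s\in\calF_0$, and let $A\in1+\LL^{-1}\sum_\alpha\varepsilon_\alpha w_\alpha+R_{-2}$. Then
\[
  A^{[\PP^1]}=G\cdot\prod_\alpha\Exp(\varepsilon_\alpha w_\alpha)\qquad\text{with }G\in1+R_{-1}.
\]
If every $\varepsilon_\alpha$ is summable, then the coefficients of $A^{[\PP^1]}$ tend to $0$, the product $\prod_{p\in\PP^1}A(1)$ converges, and it equals $A^{[\PP^1]}(1)$. If every $\varepsilon_\alpha$ is summable in weight, these three conclusions hold in weight.
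\end{lemma}

\begin{proof}
We have $\Log A\in\LL^{-1}\sum_\alpha\varepsilon_\alpha w_\alpha+R_{-2}$. Multiplying by $[\PP^1]=\LL+1$ gives
\[
  [\PP^1]\Log A=\sum_\alpha\varepsilon_\alpha w_\alpha+h,\qquad h\in R_{-1},
\]
so we may take $G=\Exp(h)$. By \eqref{eq:evaluate} we have $G(1)=\exp(h(1))$ and $(\Log A)(1)=\log A(1)$. In particular
\[
  [\PP^1]\log A(1)=\sum_\alpha\varepsilon_\alpha+h(1).
\]
If the $\varepsilon_\alpha$ are summable, then so is this element, and each $\Exp(\varepsilon_\alpha w_\alpha)$ lies in $R$. Both $A^{[\PP^1]}(1)$ and $\prod_pA(1)$ are then equal to $\exp(h(1))\prod_\alpha\exp(\varepsilon_\alpha)$. Since $\Hdg$ is a continuous ring homomorphism, the same argument applies in weight.
\end{proof}

Taking $A=1+(u-1)w$ in Lemma~\ref{lem:evaluation} shows that $\prod_pu$ is the value at $w=1$ of $(1+(u-1)w)^{[\PP^1]}$. So Definition~\ref{defn:summable} agrees with the usual motivic Euler product~\cite{Bilu} with a constant local factor.

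\subsection{Completing the proof of the Main Theorem}\label{subsec:finish}

Put
\[
  \varepsilon_\alpha=[D_\alpha]\LL^{1-n}-1,\qquad A(w)=F(w)\prod_\alpha(1-\LL^{-1}w_\alpha).
\]
By Proposition~\ref{prop:local}(ii) and (iii), $A$ has the form required in Lemma~\ref{lem:evaluation}. Using \eqref{eq:rank}, we also find
\[
  A(1)=(1-\LL^{-1})^{\rho}\,[X]\,\LL^{-n}.
\]
Since $(1-\LL^{-1}w_\alpha)^{[\PP^1]}=(1-w_\alpha)(1-\LL^{-1}w_\alpha)$, we have
\begin{equation}\label{eq:factorization}
  F(w)^{[\PP^1]}=\frac{W(w)}{\prod_\alpha(1-w_\alpha)},
  \qquad\text{where}\quad
  W(w)=\frac{A(w)^{[\PP^1]}}{\prod_\alpha(1-\LL^{-1}w_\alpha)} .
\end{equation}
Writing $W=\sum_mW_mw^m$, Theorem~\ref{thm:exact} becomes
\[
  [H_\delta]\,\LL^{\delta\cdot K_X}=[Y]\sum_{m\le d}W_m .
\]

Suppose that every $\varepsilon_\alpha$ is summable. Then $W\in R$ by Lemma~\ref{lem:evaluation}, and as $\delta\to\infty$ the right side tends to
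\[
  [Y]\,W(1)=\LL^n(1-\LL^{-1})^{r-s}\prod_{p\in\PP^1}A(1)=\tau(X).
\]
If every $\varepsilon_\alpha$ is summable in weight, we get the same limit in weight. So parts (a) and (b) of Theorem~\ref{thm:main} reduce to summability. For an irreducible projective variety $V$ of dimension $e$, put $\varepsilon(V)=[V]\LL^{-e}-1$. Then
\begin{equation}\label{eq:kapranov}
  \Exp(\varepsilon(V)w)=(1-w)\sum_{j\ge0}[\Sym^jV]\,\LL^{-je}\,w^j .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By \eqref{eq:kapranov}, $\varepsilon(V)$ is summable exactly when $[\Sym^jV]\LL^{-je}$ converges. Vakil and Wood~\cite{Vakil-Wood} showed that this holds if $V$ is stably birational to a curve; we recall why. If $V$ and $V'$ are stably birational then $\varepsilon(V)-\varepsilon(V')\in\calF_{-1}$, so $\varepsilon(V)$ is summable if and only if $\varepsilon(V')$ is. For a smooth projective curve $C$ of genus $\gamma$ and $j\ge2\gamma-1$, the Abel--Jacobi map gives $[\Sym^jC]=[\Pic^0C]\,[\PP^{j-\gamma}]$. Hence $[\Sym^jC]\LL^{-j}$ converges.
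\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
The group $H^{2e}_c(V)(e)$ is $\QQ(0)$, and $H'=\bigoplus_{k<2e}H^k_c(V)(e)$ has weights at most $-1$. The cohomology of $\Sym^jV$ is the $j$th graded symmetric power of that of $V$. So by \eqref{eq:kapranov}, $\Hdg(\sigma_j(\varepsilon(V)))$ is the signed class of the $j$th graded symmetric power of $H'$. This has weights at most $-j$, so $\varepsilon(V)$ is summable in weight.
\end{proof}

Part (c) is proved in Section~\ref{subsec:negative}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We check the hypothesis of Theorem~\ref{thm:main}(a). If the original group $B$ has finitely many orbits, then each $D_\alpha$ contains a dense orbit. Homogeneous spaces of connected solvable groups are rational~\cite{Rosenlicht}, so $D_\alpha$ is rational.

If $n\le2$ there is nothing to check. Suppose $n=3$, and embed $Y\cong\GG_m^r\times\AA^b$ in $(\PP^1)^3$. Let $\Gamma$ be the normalized graph of the birational map $X\dashrightarrow(\PP^1)^3$, and let $D_\alpha'\subseteq\Gamma$ be the strict transform of $D_\alpha$. If $D'_\alpha$ is not contracted by $\Gamma\to(\PP^1)^3$, then it is birational to a component of $(\PP^1)^3\setminus Y$, and so is rational. If it is contracted, then it is ruled, by Abhyankar's theorem on exceptional divisors over a smooth variety~\cite[VI.1.2]{Kollar}. In either case $D_\alpha$ is birational to the product of a curve with $\PP^1$.
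\end{proof}

\subsection{Volumes of contact loci}\label{subsec:volumes}

Here we supply the proof of Proposition~\ref{prop:local}. Write $J_jV$ for the scheme of $j$-jets of $V$. Part (i) is a change of variables with parameters, and we follow the argument of Denef--Loeser~\cite[Lemma~3.4]{Denef-Loeser}.

Fix $m$ and put $e=\kappa\cdot m$. For $\nu\in N_m$, regarded as an arc on $X$, define a morphism of smooth $\OO$-schemes
\[
  \theta_\nu\colon Q_\OO\to X_\OO,\qquad q\mapsto g(q)\,\nu .
\]
We view $Q$ as an open subset of $\AA^n$. Given $q\in Q(\OO)$, choose local coordinates on $X$ at the center of the arc $\theta_\nu(q)$. In these coordinates, for $v\in z\OO^n$,
\begin{equation}\label{eq:taylor}
  \theta_\nu(q+v)=\theta_\nu(q)+Jv+(\text{terms of degree $\ge2$ in $v$}),
\end{equation}
where the matrix $J$ and all other coefficients have entries in $\OO$.

\begin{lemma}\label{lem:jacobian}
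We have $\ord\det J=e$. Moreover, let $j\ge2e$ and let $y'$ be an arc with the same $j$-jet as $\theta_\nu(q)$. Then $y'=\theta_\nu(q+v)$ for some $v\in z^{j+1-e}\OO^n$.
\end{lemma}

\begin{proof}
Over $K$, the map $\theta_\nu$ takes values in $Y$. By Lemma~\ref{lem:tower},
\[
  t(\theta_\nu(a,c))=a\,t(\nu),\qquad
  x_i(\theta_\nu(a,c))=\chi_i(a)\,c_i+(\text{a function of }a,c_1,\dots,c_{i-1}).
\]
Therefore $\theta_\nu^*\omega$ is the standard volume form of $\AA^n$ multiplied by a Laurent monomial in $a$, and this monomial is a unit at $q$. On the other hand, let $f_\alpha$ be local equations of the $D_\alpha$. In our local coordinates, $\omega$ is the standard volume form multiplied by $\prod_\alpha f_\alpha^{-\kappa_\alpha}$ and by a unit. The arc $\theta_\nu(q)$ has contact vector $m$, so comparing the two expressions gives $\ord\det J=\kappa\cdot m$.

In particular $e\ge0$, and $J'=z^eJ^{-1}$ has entries in $\OO$. Write $y'=\theta_\nu(q)+z^{j+1}\xi$ with $\xi\in\OO^n$, and put $v=z^{j+1-e}v'$. After multiplication by $z^{-j-1}J'$, the equation $\theta_\nu(q+v)=y'$ becomes
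\[
  v'+z^{j+1-2e}P(v')=J'\xi ,
\]
where $P$ is a vector of power series with coefficients in $\OO$ which converges on $\OO^n$. Since $j+1-2e\ge1$, this has a solution $v'\in\OO^n$ by iteration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
(i) Take $j\ge\max(2e,|m|)$, and consider the map
\[
  \Theta\colon N_m\times J_jQ\to A_{m,j},\qquad(\nu,q)\mapsto\theta_\nu(q)\bmod z^{j+1}.
\]
It has constructible graph. Since jets lift to arcs, it is surjective by Lemma~\ref{lem:normal-form}.

Suppose that $\theta_{\nu'}(q')$ and $\theta_\nu(q)$ have the same $j$-jet. By Lemma~\ref{lem:jacobian}, $\theta_{\nu'}(q')=\theta_\nu(q+v)$ with $v\in z^{j+1-e}\OO^n$. The uniqueness in Lemma~\ref{lem:normal-form} then gives $\nu'=\nu$ and $q'=q+v$. For such $v$, the higher terms in \eqref{eq:taylor} vanish modulo $z^{j+1}$. By the Smith normal form, the kernel of $J$ on $(\OO/z^{j+1})^n$ has dimension $e$ and consists of multiples of $z^{j+1-e}$. So the fiber of $\Theta$ through $(\nu,q)$ is $\{\nu\}\times(q+\ker J)$, an affine linear space of dimension $e$.

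Each fiber projects bijectively onto some set of $e$ coordinates of $(\OO/z^{j+1})^n$. Partition $A_{m,j}$ according to the first set of coordinates that works. This gives a bijection $N_m\times J_jQ\to A_{m,j}\times\AA^e$ with constructible graph. Hence
\[
  [N_m]\,[Y]\,\LL^{nj}=\LL^e\,[A_{m,j}]=\LL^{e+n(j+1)}\mu_m ,
\]
which is (i).

(ii) The complement in $J_jX$ of the sets $A_{m,j}$ with $|m|\le j$ is $J_jD$. By a theorem of Musta\c{t}\u{a}~\cite{Mustata}, $\dim J_jD\le(j+1)(n-\lambda)$, where $\lambda>0$ is the log canonical threshold of $(X,D)$. Thus
\[
  [X]\LL^{-n}-\sum_{|m|\le j}\mu_m=[J_jD]\,\LL^{-n(j+1)}\longrightarrow0 .
\]
An arc with $|m|>j$ has its $j$-jet in $J_jD$, so the same bound shows that $\mu_m\to0$.

(iii) As $D$ is reduced, its singular locus has dimension at most $n-2$. So $J_1D$ has dimension at most $2n-2$, both over the smooth locus and over the singular locus. This gives $\mu_m\in\calF_{-2}$ for $|m|\ge2$.

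An arc has contact vector $e_\alpha$ exactly when it crosses $D$ transversally at a point of the open set $D_\alpha^\circ\subseteq D_\alpha$ where $D$ is smooth. Hence $\mu_{e_\alpha}=[D_\alpha^\circ](\LL-1)\LL^{-n-1}$, which is congruent to $[D_\alpha]\LL^{-n}$ modulo $\calF_{-2}$.
\end{proof}

\subsection{Negative examples}\label{subsec:negative}

We now show that convergence in weight cannot always be improved to convergence in $\Mhat$. The failure is already visible in $\calF_0/\calF_{-1}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Let $V_\alpha$ be a smooth projective model of $D_\alpha$, so that $\varepsilon(V_\alpha)\equiv\varepsilon_\alpha$ modulo $\calF_{-1}$. Combining Theorem~\ref{thm:exact}, \eqref{eq:factorization}, the factorization in Lemma~\ref{lem:evaluation}, and \eqref{eq:kapranov}, we obtain
\begin{equation}\label{eq:leading}
  [H_\delta]\,\LL^{\delta\cdot K_X-n}\equiv\prod_\alpha[\Sym^{d_\alpha}V_\alpha]\,\LL^{-d_\alpha(n-1)}\pmod{\calF_{-1}} .
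\end{equation}

The Hodge--Deligne polynomial of a variety of dimension $e$ has degree at most $e$ in each of its variables $u,v$. It therefore sends $\calF_i\subseteq\calM$ into $(uv)^i\,\ZZ[u^{-1},v^{-1}]$. Setting $u^{-1}=0$ and $v^{-1}=-\zeta$ defines a ring homomorphism
\[
  \eta\colon\calF_0/\calF_{-1}\to\ZZ[\zeta].
\]
Let $V$ be smooth, irreducible and projective of dimension $e$. By Serre duality and Hodge symmetry,
\[
  \eta([V]\LL^{-e})=\sum_kh^{e,e-k}(V)\,\zeta^k=\sum_kh^0(V,\Omega^k)\,\zeta^k .
\]
Likewise $\eta([\Sym^jV]\LL^{-je})$ is the Hilbert series of the $j$th graded symmetric power of $\bigoplus_kH^0(V,\Omega^k)$. This polynomial has constant term $1$. If $H^0(V,\Omega^k)\neq0$ for some even $k>0$, then it has degree at least $jk$.

So under the hypothesis of (c), the image of \eqref{eq:leading} under $\eta$ has degree tending to infinity as $\delta\to\infty$. A convergent sequence in $\calF_0$ is eventually constant modulo $\calF_{-1}$, so our sequence diverges.
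\end{proof}

\begin{example}\label{ex:fourfold}
Let $S$ be a smooth quartic surface in a hyperplane $\Pi\subset\PP^4$. Let $X$ be the blow-up of $\PP^4$ along $S$, with hyperplane class $h$ and exceptional divisor $E$. The classes $h$ and $4h-E$ are nef and form a basis of $\Pic X$. Hence $-K_X=5h-E$ is ample, and $X$ is a Fano fourfold.

The translations of $Y=\PP^4\setminus\Pi$ fix $\Pi$ pointwise, so they lift to $X$, and \eqref{eq:star} holds with $B=\GG_a^4$. The boundary consists of the strict transform $D_1\cong\PP^3$ of $\Pi$ and the $\PP^1$-bundle $D_2=E$ over $S$. The $2$-form of $S$ pulls back to $D_2$, and \eqref{eq:leading} gives
\[
  \eta\bigl([H_\delta]\,\LL^{\delta\cdot K_X-4}\bigr)=1+\zeta^2+\dots+\zeta^{2d_2}.
\]
Thus the Question has a negative answer for $X$. Nevertheless, the normalized classes converge in weight by Theorem~\ref{thm:main}(b), and the spaces of based maps satisfy homological stability by~\cite[Theorem~A]{BHM}.
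\end{example}

\begin{remark}
In Manin's conjecture one is allowed to shrink the open set that the curves must meet. This does not remove the divergence in Theorem~\ref{thm:main}(c). Let $Y'\subseteq Y$ be nonempty and open. A general $B$-translate of any $f\in H_\delta$ meets $Y'$, so the maps meeting $Y'$ form a dense open subset of $H_\delta$. By \eqref{eq:leading} we have $\dim H_\delta=n-\delta\cdot K_X$. The complement of this open subset therefore contributes only to $\calF_{-1}$, and \eqref{eq:leading} is unchanged.
\end{remark}

\end{document}
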